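\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Lie}{\mathcal L\mathrm{ie}}
\newcommand{\Mod}{\mathcal M\mathrm{od}}
\newcommand{\Alg}{\mathcal A\mathrm{lg}}
\newcommand{\Mor}{\mathfrak{Alg}}
\newcommand{\Lag}{\mathrm{Lag}}
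\newcommand{\Span}{\mathrm{Span}}
\newcommand{\Grid}{\mathrm{Grid}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\tp}{\mathrm{top}}

\title[Interacting BV Quantization as a Functor]{Interacting Batalin--Vilkovisky Quantization\\ as a Functor of $(\infty,n)$-Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Batalin--Vilkovisky (BV) quantization of perturbative interacting theories is functorial in every codimension. For each $n$ we construct a symmetric monoidal functor from the $(\infty,n)$-category of $(n-1)$-shifted symplectic formal moduli problems and iterated Lagrangian correspondences to the higher Morita category of curved deformations of $\mathrm E_n$-algebras. On $(-1)$-shifted symplectic formal moduli problems it gives the BV complex of half-densities. The construction uses no associator, polarization or propagator. It follows that every perturbative AKSZ theory has a canonical quantization as a fully extended oriented topological field theory.
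\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Gwilliam and Haugseng \cite{GH} showed that \emph{linear} BV quantization is a symmetric monoidal functor. They proposed extending it to iterated linear Lagrangian correspondences, so that composing with the AKSZ construction \cite{AKSZ,PTVV,CHS} would quantize free topological field theories all the way down to a point.

The theories one most wants to quantize, such as Chern--Simons theory or the Poisson sigma model, are not free. An interacting theory is normally quantized by solving the quantum master equation order by order. Solutions need not exist and need not be unique, whereas a functor requires coherent choices for all correspondences in all dimensions at once.

We show that no equation has to be solved, provided one quantizes half-densities in place of functions. Let $X=B\g$ be the formal moduli problem of a Lie algebra $\g$, with a shifted symplectic form $\omega$. There are three steps.
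\begin{enumerate}
\item We replace $\g$ by $\g[\epsilon]$, where $|\epsilon|=-1$, together with its derivation $\partial/\partial\epsilon$. A closed $2$-form on $X$ is the same as a central extension of this object of weight two. This extension is the nonlinear substitute for the Heisenberg Lie algebra.
\item We take an enveloping algebra and set the central element to $1$, as in the linear theory. The derivation deforms the result.
\item The result is too large: it contains the linear quantization of the tangent complex $V=\g[1]$. We remove this factor by taking invariants for the adjoint action of $V=\epsilon\g$.
\end{enumerate}
The third step is the only one that uses nondegeneracy. It works because an isotropic correspondence is Lagrangian exactly when the relevant complex of invariants is a de Rham complex.

\subsection{The Main Theorem}

Let $\Lag_n$ be the symmetric monoidal $(\infty,n)$-category of $(n-1)$-shifted symplectic formal moduli problems and iterated Lagrangian correspondences. A higher morphism describes a field theory on an $n$-cube with defects. It has a Lie algebra $\g_c$ of compactly supported fields, and the Chevalley--Eilenberg chains $C_*(\g_c)$ are the distributions on these fields. They form a \emph{classical} functor from $\Lag_n$ to the higher Morita category $\Mor_n$ of \cite{H1}. On objects it takes $B\g$ to the enveloping $\mathrm E_n$-algebra $U_n(\g)$, whose Koszul dual is $\cO(B\g)$.

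The target of our functor is the $(\infty,n)$-category $\Mor_n^{\mathrm{cv}}$ of \emph{curved formal deformations} (Definition~\ref{def:cv}). An object is an $\mathrm E_n$-algebra with a Maurer--Cartan element over $k[[t]]$ in its higher Hochschild complex. For $n=0$ this is a mixed complex $M$, that is, a module over $K_0=k[u]/u^2$ with $|u|=1$. We write $M^\vee[[t]]$ for the $k[[t]]$-module $\Hom_{K_0}(M,k)$.

\begin{thm}\label{thm:main}
For every $n\geq0$ there is a symmetric monoidal functor of $(\infty,n)$-categories
\[ \Q\colon \Lag_n\longrightarrow\Mor_n^{\mathrm{cv}} \]
with the following properties.
\begin{enumerate}
\item[(i)] After forgetting the deformation, $\Q$ is the classical functor twisted by a character. Its values are $C_*(\g_c;k_\rho)$, for characters $\rho$ of $\g_c$ compatible with all algebra and module structures.
\item[(ii)] For $n\geq1$ the twist is trivial on objects, so $\Q(B\g)$ is a curved deformation of $U_n(\g)$.
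\item[(iii)] An $n$-endomorphism of the unit of $\Lag_n$ is a $(-1)$-shifted symplectic formal moduli problem $X$, and $\Q(X)$ is then given by a mixed complex. If $S$ is the action in Darboux coordinates on a minimal model of $X$, then
\[ \Q(X)^\vee[[t]]\simeq\bigl(\cO(X)[[t]],\ \hbar\Delta+\{S,-\}+\Delta S\bigr),\qquad \hbar=\pm t^2 . \]
\end{enumerate}
\end{thm}

The sign of $\hbar$ depends only on conventions. The differential in (iii) is $\hbar\,e^{-S/\hbar}\Delta\,e^{S/\hbar}$, the BV operator on half-densities. One cannot require the constant function $1$ to lift to a cocycle. That is the quantum master equation, and it already fails for $T^*[-1]B\mathfrak l$ when the Lie algebra $\mathfrak l$ is not unimodular \cite{BL}.

\subsection{AKSZ Theories}

Composing $\Q$ with the classical AKSZ construction gives the interacting counterpart of the field theories envisaged in \cite[\S1.3]{GH}.

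\begin{cor}\label{cor:aksz}
Every $(n-1)$-shifted symplectic formal moduli problem $X=B\g$, with $n\geq1$, determines a symmetric monoidal functor
\[ \mathrm{Bord}^{\mathrm{or}}_n\longrightarrow\Lag_n\xrightarrow{\ \Q\ }\Mor_n^{\mathrm{cv}} . \]
It takes a point to a curved deformation of $U_n(\g)$. It takes a closed oriented $n$-manifold $M$ to the BV complex of the AKSZ theory $\Map(M,X)$, in the sense of Theorem~\ref{thm:main}(iii).
\end{cor}

This covers Chern--Simons theory for any metric Lie algebra, nonabelian BF theory in any dimension, and the Poisson and Courant sigma models expanded around a constant map. No framing or unimodularity hypothesis is needed. Since $\Q$ is defined on all of $\Lag_n$, it also quantizes all Lagrangian boundary conditions and interfaces, compatibly with their fusion.

\subsection{Relation to Earlier Work}

Individual symplectic objects have been quantized by other means: for positive shifts using the formality of $\mathrm E_n$ \cite{T,CPTVV}, and for shifts $-1$ and $0$, and Lagrangians in the latter, by obstruction theory \cite{P1,P2,P3}. Quantizations of Betti mapping stacks are studied in \cite{FGK}. Gluing in codimension one is treated in \cite{CMR} for theories with a polarization, and in \cite{JPZ} for linear relations between odd symplectic spaces. The classical higher categories are due to \cite{H2,CHS,HMS}. We know of no earlier quantization functor on nonlinear iterated Lagrangian correspondences.

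Two older ideas underlie our construction. \v Severa \cite{S} observed that Khudaverdian's BV operator on half-densities \cite{Kh} arises from the differential $d+\omega\wedge$ on forms. This is the dual of step (2) for $n=0$, and we use his computation in \S\ref{sec:bv}. For $n=1$ and a strict invariant pairing, step (2) gives the noncommutative Weil algebra of Alekseev and Meinrenken \cite{AM}. That algebra is the tensor product of $U(\g)$ with a Clifford algebra. Its derivation is the commutator with the cubic Dirac operator (see also \cite{Ko}), whose square is essentially the Casimir element. Discarding the Clifford factor therefore leaves $U(\g)$ with curvature $t^2$ times the Casimir. This example, which we use only as motivation, explains why curvature appears and why $\hbar$ is a square. Step (3) removes the analogous factor coherently, for all $n$ and all correspondences.

Our results are perturbative: we do not glue the quantizations of different formal neighborhoods in a stack. We also do not compare $\Q$ with the quantizations of \cite{CPTVV}, and we do not construct numerical partition functions, which require a solution of the quantum master equation.

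\subsection{Notation and Conventions}

We work with cochain complexes over a field $k$ of characteristic zero, and all constructions are derived. We write $\Lie$ for the $\infty$-category of dg Lie algebras whose underlying complex is perfect. By \cite{DAGX} these correspond to formal moduli problems with perfect tangent complex, the only ones we consider. Complexes are regarded as abelian Lie algebras, and $\Omega$ denotes the loop functor.

In any presentably symmetric monoidal stable $k$-linear $\infty$-category, the functor $C_*$ takes products of Lie algebras to tensor products and preserves sifted colimits. The $\mathrm E_m$-algebra $U_m(\g)=C_*(\Omega^m\g)$ is left adjoint, as a functor of $\g$, to a functor $B\mapsto B[m-1]$, and $U_1$ is the usual enveloping algebra \cite{GH,GR,Kn}.

We use two standard monoidal structures.
\begin{itemize}
\item If $A$ is a commutative group object of $\cC$, then $\cC_{/A}$ is symmetric monoidal, with $(x,f)\otimes(y,g)=(x\times y,f+g)$.
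\item If $H$ is a cocommutative bialgebra in a symmetric monoidal $\infty$-category $\cC$, then $\Mod_H(\cC)$ is symmetric monoidal, with $H$ acting diagonally on tensor products \cite[\S2.2]{R}.
\end{itemize}

\begin{remark}\label{rmk:hopf}
A symmetric monoidal functor $L\colon\cC\to\cC'$ induces a symmetric monoidal functor $\Mod_H(\cC)\to\Mod_{LH}(\cC')$. A right adjoint of $L$ lifts to a right adjoint of this functor, and the lift is therefore lax symmetric monoidal.
\end{remark}

\section{Correspondences and Morita Categories}

In this section we define the source and the target of $\Q$. We fix $n$ and write $A$ for the abelian Lie algebra $k[n]$.

\subsection{Closed Forms as Cocycles}

Let $\fa=k[-1]$ be the abelian Lie algebra spanned by $\partial/\partial\epsilon$. For $\g\in\Lie$ set
\[ V=\epsilon\g\simeq\g[1],\qquad \h_0=\g\otimes k[\epsilon],\qquad \h=\fa\ltimes\h_0 . \]
There are fibre sequences $V\to\h_0\to\g$ and $\h_0\to\h\to\fa$, and $V$ is abelian. As functors of $\g$, the objects $V$, $\h_0$ and $\h\in\Lie_{/\fa}$ preserve finite limits. We grade $\h$ by giving $\g$, $V$ and $\fa$ the weights $0$, $1$ and $-1$.

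The cochains of $\h_0$ are the completed forms on $X=B\g$, and
\begin{equation}\label{eq:weil}
C^*(\h)=\Bigl(\prod\nolimits_p\Omega^p(X)[[t]],\ L_Q+t\,d\Bigr).
\end{equation}
Here $Q$ is the Chevalley--Eilenberg differential of $\g$, and $t$ is dual to $\partial/\partial\epsilon$. The cochains supported in weight $2$ form the complex $\prod_{p\geq2}t^{p-2}\Omega^p(X)$ of closed $2$-forms. So the definition of \cite{PTVV} reads as follows.

\begin{defn}
A \emph{closed $2$-form} of degree $n-1$ on $B\g$ is a map of graded Lie algebras $\omega\colon\h\to A$, where $A$ has weight $2$. We write $\cP$ for the $\infty$-category of pairs $(\g,\omega)$. It is symmetric monoidal under the product of Lie algebras and the sum of forms.
\end{defn}

The restriction of $\omega$ to $V$ is the underlying pairing $\Lambda^2V\to k[n-1]$. The functor $\cP\to\Lie$ is a right fibration, so it creates pullbacks.

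\subsection{Compactly Supported Fields}

Let $I=([k_1],\dots,[k_n])\in\Delta^{\times n}$. A \emph{cell} of $I$ is a tuple of intervals $(i_r,j_r)$ with $0\leq i_r\leq j_r\leq k_r$. The cells form a poset $\Sigma^I$, with an arrow from each cell to each of its subcells. A functor $Y\colon\Sigma^I\to\cC$ is an \emph{iterated span} if in each direction
\[ Y(i,l)\simeq Y(i,j)\times_{Y(j,j)}Y(j,l)\qquad(i\leq j\leq l). \]
We write $\Span_I(\cC)$ for the $\infty$-category of these. As $I$ varies they form an $n$-uple category object \cite{H2}.

A \emph{grid} is a tuple $o=(\sigma_r\colon[m_r]\to[k_r])_r$ of maps in $\Delta$. Grids form the category $\Grid_I=\prod_r(\Delta_{/[k_r]})^{\mathrm{op}}$. A grid is made up of a set $c(o)$ of $m_1\cdots m_n$ cells. Its \emph{hull} $|o|$ is the cell with intervals $(\sigma_r(0),\sigma_r(m_r))$. Every morphism factors as an \emph{inert} one, which restricts to a rectangular subgrid, followed by an \emph{active} one, given by endpoint-preserving maps. Active morphisms preserve hulls. We regard cells as grids with all $m_r=1$.

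For $J\subset\{1,\dots,n\}$ and $a\in\prod_{r\in J}[m_r]$, let $o_{J,a}$ be the cell obtained from $|o|$ by replacing the $r$th interval by $(\sigma_r(a_r),\sigma_r(a_r))$ for each $r\in J$.

\begin{defn}\label{def:N}
Let $\cC$ be pointed with finite limits, and let $Y\in\Span_I(\cC)$. Define $NY\colon\Grid_I\to\cC$ by taking $NY(o)$ to be the total fibre of the $n$-cube $J\mapsto\prod_aY(o_{J,a})$.
\end{defn}

For $n=1$ this is
\[ NY(i_0,\dots,i_m)=\fib\Bigl(Y(i_0,i_m)\to\prod\nolimits_aY(i_a,i_a)\Bigr). \]
In general $N$ is the composite of $n$ such constructions, one in each direction. If $Y$ is constant, then $NY$ takes the value $\Omega^nY$ on every cell. For an iterated span $\g$ of Lie algebras and a cell $o$, we write $\g_c=N\g(o)$.

\begin{lemma}\label{lem:N}
\begin{enumerate}
\item[(i)] The map $NY(o)\to\prod_{b\in c(o)}NY(b)$ is an equivalence.
\item[(ii)] In each direction, the simplicial object $[p]\mapsto NY(i,j,\dots,j,l)$, with $p+1$ copies of $j$, is the \v Cech nerve of $NY(i,j,l)\to NY(i,l)$.
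\end{enumerate}
\end{lemma}

\begin{proof}
The one-dimensional construction preserves finite limits, so we may assume $n=1$. Then $Y(i_0,i_m)$ is the fibre product of the $Y(i_{a-1},i_a)$ over the $Y(i_a,i_a)$, and taking fibres gives (i). For (ii), note that $NY(i,j,l)$ is the fibre of a map $NY(i,l)\to Y(j,j)$. Both simplicial objects are given by $[p]\mapsto\fib(NY(i,l)\to Y(j,j)^{p+1})$.
\end{proof}

\subsection{Lagrangian Correspondences}

An object of $\Span_I(\cP)$ is an iterated isotropic correspondence. For a cell $o$ and its subcells $o'$, the forms give pairings $V(o)\otimes V(o')\to k[n-1]$ that are natural in $o'$. Applying $N$ gives a pairing
\begin{equation}\label{eq:pairing}
V(o)\otimes NV(o)\longrightarrow k[-1].
\end{equation}

\begin{defn}
An iterated isotropic correspondence is \emph{Lagrangian} if \eqref{eq:pairing} is perfect for every cell $o$.
\end{defn}

This is the usual condition. For an object it says that $\omega$ is symplectic. For a span $X\leftarrow L\to X'$ it says that $T_L$ is dual, up to the appropriate shift, to the fibre of $T_L\to T_X\oplus T_{X'}$.

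The condition is closed under composition, since $V(i,l)$ is a pullback and, by Lemma~\ref{lem:N}, $NV(i,l)$ is the corresponding pushout. It is also closed under products. The spaces of Lagrangian objects of $\Span_I(\cP)$ therefore form a commutative monoid in $n$-uple Segal spaces. We define $\Lag_n$ to be its underlying symmetric monoidal $(\infty,n)$-category, in the sense of \cite{H2}.

\subsection{Curved Deformations of the Morita Category}

We recall the construction of \cite{H1}. Let $\cC$ be symmetric monoidal. An \emph{$I$-algebra} in $\cC$ is a functor $\Grid_I\to\cC^\otimes$ that lies over $o\mapsto c(o)_+$ and preserves inert morphisms. It consists of an object $B(b)$ for each cell and coherent multiplications $\bigotimes_{b\in c(o)}B(b)\to B(|o|)$. For $I=([0],\dots,[0])$ it is an $\mathrm E_n$-algebra. The $I$-algebras form an $\infty$-category $\Alg_I(\cC)$, symmetric monoidal under the cellwise tensor product. We write $\Alg_I$ when $\cC=\Mod_k$.

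An $I$-algebra $B$ is \emph{composite} if in each direction the maps
\[ B(i,j)\otimes_{B(j,j)}B(j,l)\to B(i,l) \]
are equivalences. Sifted colimits in $\Alg_I$ are computed cellwise, so composite algebras are closed under tensor products and sifted colimits. They form an $n$-uple category object $\Alg_I^{\mathrm{comp}}$ in symmetric monoidal $\infty$-categories, whose underlying $(\infty,n)$-category is $\Mor_n$.

Let $K=K_n=\Sym(k[-n-1])$, made into a bialgebra by declaring its generator primitive. A commutative algebra determines a constant $I$-algebra, so $K$ is a cocommutative bialgebra in $\Alg_I^{\mathrm{comp}}$, naturally in $I$. Passing to modules commutes with limits of monoidal $\infty$-categories, and hence preserves the Segal conditions.

\begin{defn}\label{def:cv}
Let $\Mor_n^{\mathrm{cv}}$ be the symmetric monoidal $(\infty,n)$-category underlying $I\mapsto\Mod_K(\Alg_I^{\mathrm{comp}})^\simeq$.
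\end{defn}

\begin{remark}
Let $B$ be an $\mathrm E_n$-algebra with center $Z(B)$. A $K$-module structure on $B$ in $\mathrm E_n$-algebras is an $\mathrm E_{n+1}$-map $K\to Z(B)$ \cite[\S5.3.1]{HA}. Since $K=U_{n+1}(\fa)$, this is a Lie map $\fa\to Z(B)[n]$, that is, a Maurer--Cartan element over $C^*(\fa)=k[[t]]$. This is the standard notion of a formal deformation of $B$ up to Morita equivalence \cite{DAGX,T}. For $n=1$ it is a curved $A_\infty$-deformation.
\end{remark}

\section{The Quantization Functor}\label{sec:Q}

We first turn iterated spans of Lie algebras with symmetries into $I$-algebras. We then add central extensions, define $\Q$, and compute its classical limit.

\subsection{Invariant Enveloping Algebras}

Let $\cE$ be the $\infty$-category of retractions $\fb\to\mathfrak e\to\fb$ in $\Lie$. We call $\fb$ the \emph{base} and $\fk=\fib(\mathfrak e\to\fb)$ the \emph{kernel}. The base functor $\cE\to\Lie$ is a Cartesian fibration, whose Cartesian morphisms are the equivalences on kernels. We call a morphism \emph{vertical} if it is an equivalence on bases. We identify a Lie algebra $\fm$ with the retraction $0\to\fm\to0$.

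Let $\Perf(\fb)$ be the $\infty$-category of $\fb$-modules with perfect underlying complex. The semidirect product identifies the fibre $\cE_\fb$ with Lie algebras in $\Perf(\fb)$ \cite[Ch.~6]{GR}. We form $C_*(\fk)$ in $\Ind\Perf(\fb)$, and write
\[ \Gamma(\fb;-)\colon\Ind\Perf(\fb)\to\Mod_k \]
for the colimit-preserving extension of $C^*(\fb;-)$. Concretely, $\Gamma(\fb;C_*(\fk))$ consists of the cochains on $\fb$ whose values have bounded polynomial degree.

Definition~\ref{def:N} has a relative form for $Y\in\Span_I(\cE)$: we pull the cube back to the base $\fb(|o|)$ of its initial vertex, and take the total fibre in $\cE_{\fb(|o|)}$. The resulting functor $NY\colon\Grid_I\to\cE$ has base $\fb(|o|)$ and kernel $N\fk(o)$. Let $\Span_I(\cE)^{\mathrm v}$ be the subcategory with the cellwise vertical morphisms, symmetric monoidal under the product.

\begin{propn}\label{prop:Phi}
There is a lax symmetric monoidal functor $\Phi\colon\Span_I(\cE)^{\mathrm v}\to\Alg_I$, natural in $I$, whose value on a cell is
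\[ \Phi(Y)(o)=\Gamma\bigl(\fb(o);\,C_*(N\fk(o))\bigr). \]
The elements $1$ define a map from the unit $I$-algebra to $\Phi(Y)$. Moreover:
\begin{enumerate}
\item[(i)] If $\fm$ has base $0$, then $\Phi(\fm)\otimes\Phi(Y)\to\Phi(\fm\times Y)$ is an equivalence.
\item[(ii)] $\Phi$ takes the \v Cech nerve of a vertical morphism to a colimit diagram.
\item[(iii)] If $\fm$ has base $0$, then $\Phi(\fm)$ is composite. If $\fm$ is also constant and abelian, then $\Phi(\fm)$ is the constant bialgebra $\Sym(\fm[1-n])$.
\end{enumerate}
\end{propn}

\begin{proof}
Let $\cV$ be the $\infty$-category of spans in $\cE$ whose backward leg is Cartesian and whose forward leg is vertical. It is the coCartesian fibration over $\Lie^{\mathrm{op}}$ classifying $\fb\mapsto\cE_\fb$ \cite{BGN}, and the product in $\cE$ makes it symmetric monoidal. By Lemma~\ref{lem:N}(i), the spans
\[ \prod\nolimits_{b\in c(o)}NY(b)\longleftarrow NY(o)\longrightarrow NY(|o|) \]
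are morphisms of $\cV$. Proposition~\ref{prop:spans} shows that they are the multiplications of an $I$-algebra, and that we obtain a symmetric monoidal functor $\Span_I(\cE)^{\mathrm v}\to\Alg_I(\cV)$.

Let $\cW\to\Lie^{\mathrm{op}}$ classify $\fb\mapsto\Ind\Perf(\fb)$, with the external tensor product. Taking chains fibrewise is a symmetric monoidal functor $\cV\to\cW$. The functors $\Gamma(\fb;-)$ assemble to the right adjoint $\Gamma$ of the symmetric monoidal inclusion $\Mod_k\to\cW$ of the fibre over $0$. So $\Gamma$ is lax symmetric monoidal, and we define $\Phi$ as the composite
\[ \Span_I(\cE)^{\mathrm v}\to\Alg_I(\cV)\xrightarrow{C_*}\Alg_I(\cW)\xrightarrow{\Gamma}\Alg_I. \]
The unit of $\cV$ is initial, which gives the map from the unit $I$-algebra.

Part (i) holds because $\Gamma(\fb;-)$ is $k$-linear and preserves colimits. For (ii), the functor $N$ preserves \v Cech nerves. In a stable $\infty$-category every \v Cech nerve is a colimit diagram. Sifted colimits of Lie algebras in $\Ind\Perf(\fb(o))$ are computed on underlying objects, and $C_*$ and $\Gamma$ preserve them.

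By Lemma~\ref{lem:N}(ii), the same argument shows that $\Phi(\fm)$ is composite. Finally, constant diagrams are pulled back from $I=([0],\dots,[0])$. For abelian $\fm$, the $\mathrm E_n$-algebra $N\fm$ comes from one in $(\Mod_k,\oplus)$, where algebra and coalgebra structures are unique. On abelian Lie algebras $C_*$ is $\Sym((-)[1])$.
\end{proof}

With base $0$, the functor $\Phi$ is the classical functor of the introduction. It is a version with defects of the factorization homology of Lie algebras \cite{AF,Kn}.

\subsection{Setting the Central Element to One}

Let $\cD$ be the $\infty$-category of diagrams $\fb\to\fm\to A$ in $\Lie$. It is a slice of the arrow category over a commutative group object, hence symmetric monoidal. We abbreviate an object to $(\fb\to\fm)$, and call a morphism vertical if it is an equivalence on $\fb$. We regard a Lie algebra $\fm$ as the object $(0\to\fm)$ with the zero map to $A$.

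Forgetting the retraction but keeping its section is a symmetric monoidal functor from retractions over $A$ to $\cD$. Its right adjoint takes $(\fb\to\fm)$ to
\[ T(\fb\to\fm)=(\fb\to\fb\times_A\fm\to\fb), \]
where the section is the graph. Forgetting the map to $A$, we get a lax symmetric monoidal functor $T\colon\cD\to\cE$ that preserves pullbacks and has vertical structure maps. The kernel of $T(\fb\to\fm)$ is the central extension $\fib(\fm\to A)$ of $\fm$, with the adjoint action of $\fb$.

The composite $\Phi T$ takes the unit to $\Phi(\Omega A)=k[c]$, with $|c|=0$. It therefore lifts to $k[c]$-modules.

\begin{defn}
Let $\Psi\colon\Span_I(\cD)^{\mathrm v}\to\Alg_I$ be the lax symmetric monoidal functor
\[ \Psi(Y)=\Phi T(Y)\otimes_{k[c]}k[c]/(c-1). \]
\end{defn}

By Proposition~\ref{prop:Phi}, $\Psi$ takes \v Cech nerves of vertical morphisms to colimit diagrams. For an iterated span $\fm$ of Lie algebras we have $T(\fm\otimes Y)=\fm\times TY$, and so
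\begin{equation}\label{eq:linear}
\Psi(\fm\otimes Y)\simeq\Phi(\fm)\otimes\Psi(Y).
\end{equation}

\subsection{Definition of the Functor}

Let $G=\Omega\fa$, a group object of $\Lie$ with $\Phi(G)=K$. For $(\g,\omega)\in\cP$, the arrow $(V\to\h_0)$ is the fibre of $(V\to\h)\to(0\to\fa)$, so $G$ acts on it. The map to $A$ is invariant under this action because $\omega$ is defined on all of $\h$. The functor $\g\mapsto(V\to\h)$ takes products to fibre products over $(0\to\fa)$, and taking fibres turns these into products with the diagonal action. We obtain a symmetric monoidal functor
\[ \cP\to\Mod_G(\cD),\qquad(\g,\omega)\mapsto(V\to\h_0), \]
which preserves pullbacks. The action maps are vertical.

The functor $\Phi T$ was built from symmetric monoidal functors and right adjoints of such. By Remark~\ref{rmk:hopf} it lifts to a lax symmetric monoidal functor from $G$-modules to $K$-modules. It takes the unit to $k[c]$ with the trivial action, so $\Psi$ lifts as well.

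\begin{defn}
Let $\Q\colon\Span_I(\cP)^\simeq\to\Mod_K(\Alg_I)$ be the lax symmetric monoidal functor
\[ \Q(\g,\omega)=\Psi(V\to\h_0). \]
It is natural in $I$.
\end{defn}

It remains to show that on Lagrangian correspondences $\Q$ preserves composition and tensor products.

\subsection{Cancellation of the Linear Theory}

\begin{lemma}\label{lem:key}
If $(\g,\omega)\in\Span_I(\cP)$ is Lagrangian, then the map from the unit $I$-algebra to $\Psi(V\xrightarrow{\mathrm{id}}V)$ is an equivalence.
\end{lemma}

\begin{proof}
Fix a cell $o$, and write $V=V(o)$ and $E=NV(o)$. The retraction $NT(V\to V)(o)$ has base $V$, and its kernel is a central extension of $E$ by $k[-1]$. It is graded, with $V$ and $E$ in weight $1$ and $k[-1]$ in weight $2$. A Lie algebra concentrated in weights $1$ and $2$ is determined by its binary bracket. We may therefore represent the retraction by a strict one, given by pairings $\Lambda^2E\to k[-1]$ and $V\otimes E\to k[-1]$. The second pairing is obtained by applying $N$ to the adjoint action on the Heisenberg algebra, so it is \eqref{eq:pairing}.

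Put $P=E[1]$. After setting $c=1$, the chains of the kernel become the ind-object $\mathrm{colim}_j\,\Sym^{\leq j}(P)$. Its differential has an extra term $\Delta$ coming from the first pairing, which lowers polynomial degree by two. The Lie algebra $V$ acts by constant derivations, through the second pairing.

By hypothesis, the second pairing gives a quasi-isomorphism $P\to V^\vee$. Since $V$ and $P$ are perfect, we may use it to replace $V^\vee$ by $P$ in the cochains of $V$, as one sees from the complete filtration by cochain degree. Thus
\[ \Psi(V\to V)(o)\simeq\mathop{\mathrm{colim}}_j\ \prod_{i\geq0}\Sym^i(P[-1])\otimes\Sym^{\leq j}(P). \]
The differential is $d_P+\delta+\Delta$, where $d_P$ is internal and $\delta$ is the de Rham differential of $\Sym(P)$.

Let $\iota$ be contraction with the Euler vector field. On $\Sym^i(P[-1])\otimes\Sym^j(P)$ we have $[\delta,\iota]=i+j$. Set $h=\iota/(i+j)$ there, and $h=0$ on the constants. Then $h$ raises polynomial degree by one, so it is defined on the colimit, and it contracts the complex with differential $d_P+\delta$ onto $k\cdot1$. The operator $h\Delta$ lowers polynomial degree by one and is therefore locally nilpotent. The homological perturbation lemma applies. Since $\Delta(1)=0$, it shows that $k\cdot1$ is still a deformation retract after adding $\Delta$.
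\end{proof}

For an iterated span $\g$ of Lie algebras, let $U=\Phi(\Omega\g)$. This is a bialgebra in $\Alg_I$ whose value on a cell is the universal enveloping algebra $U(\g_c)$.

\begin{thm}\label{thm:classical}
Let $(\g,\omega)\in\Span_I(\cP)$ be Lagrangian. The unit of $\Alg_I$ has a natural $U$-module structure $k_\rho$, and there is a natural equivalence of $I$-algebras
\[ \Q(\g,\omega)\simeq k\otimes_Uk_\rho . \]
The algebra $\Q(\g,\omega)$ is composite, and $\Q$ is symmetric monoidal on Lagrangian objects.
\end{thm}

\begin{proof}
The arrow $(V\to V)$ is the fibre of $(V\to\h_0)\to(0\to\g)$. Hence $\Omega\g$ acts on it in $\Span_I(\cD)^{\mathrm v}$. The \v Cech nerve of the vertical morphism $(V\to V)\to(V\to\h_0)$ is the bar construction of this action,
\begin{equation}\label{eq:cech}
[p]\mapsto(\Omega\g)^p\otimes(V\to V).
\end{equation}
Applying $\Psi$ and using \eqref{eq:linear}, we get an action of $U$ on $\Psi(V\to V)$ and an equivalence
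\[ \Q(\g,\omega)\simeq\bigl|U^{\otimes\bullet}\otimes\Psi(V\to V)\bigr|. \]
By Lemma~\ref{lem:key}, $\Psi(V\to V)$ is the unit. This defines $k_\rho$ and proves the first claim.

Each term $U^{\otimes p}$ is composite by Proposition~\ref{prop:Phi}(iii), so the realization is composite. The functor $\Q$ preserves the unit by construction. The lax structure map for a product is the realization of a map of bar constructions. It is an equivalence on the factors $U$ by Proposition~\ref{prop:Phi}(i), and on the last factor because it preserves the element $1$.
\end{proof}

We now have a map of commutative monoids in $n$-uple Segal spaces, and hence a symmetric monoidal functor $\Q\colon\Lag_n\to\Mor_n^{\mathrm{cv}}$. On a cell, $k\otimes_Uk_\rho$ is $C_*(\g_c;k_\rho)$. This proves the existence statement and part (i) of Theorem~\ref{thm:main}.

\subsection{The Twist Vanishes on Objects}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
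Let $n\geq1$ and $I=([0],\dots,[0])$. Then $U=U_{n+1}(\g)$, and $\rho$ is an $\mathrm E_{n+1}$-map $U\to k$. By adjunction it is a Lie map $\g\to k[n]$, with a class $\rho(\omega)\in H^{n+1}(\g)$. We compute $\rho(-\omega)$ in two ways.

First, $\rho$ depends only on the restriction of $\omega$ to $\h_0$, which has weight $2$. Over $k(\sqrt{-1})$, the automorphism $\epsilon\mapsto\sqrt{-1}\,\epsilon$ of $(V\to\h_0)$ lies over the identity of $\g$ and changes the sign of this restriction. All our constructions commute with finite field extensions, so $\rho(-\omega)=\rho(\omega)$.

Second, reverse the order in the first factor of $\Grid_I=(\Delta^{\mathrm{op}})^n$. This takes an $\mathrm E_n$-algebra $B$ to its opposite $B^{\mathrm{op}}$. For a constant diagram, the cube of Definition~\ref{def:N} depends only on the underlying sets of the $[m_r]$. We therefore get a natural monoidal equivalence $\Phi(Y)^{\mathrm{op}}\simeq\Phi(Y)$. On loop objects of abelian Lie algebras the reversal induces $-1$, so it sends $c$ to $-c$. Setting $c=-1$ is the same as replacing $\omega$ by $-\omega$. Hence $\rho(-\omega)$ is the class of
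\[ U\simeq U^{\mathrm{op}}\xrightarrow{\rho^{\mathrm{op}}}k. \]
This operation on $H^{n+1}(\g)$ is natural in $\g$, so by the Yoneda lemma it is determined by the case $\g=k[n]$. There $U=k[c]$, and the operation is multiplication by $-1$. Thus $\rho(-\omega)=-\rho(\omega)$.

It follows that $\rho(\omega)=0$, and $\Q(\g,\omega)\simeq k\otimes_Uk\simeq U_n(\g)$.
\end{proof}

\section{BV Complexes and Field Theories}

In this section we identify the top-dimensional values of $\Q$, deduce Corollary~\ref{cor:aksz}, and extend $\Q$ to families.

\subsection{Endomorphisms of the Unit}

Let $I=([1],\dots,[1])$. For $\fm\in\Lie$, let $\fm^\tp$ be the iterated span with value $\fm$ on the largest cell and $0$ elsewhere. A map from $\fm^\tp$ to the constant diagram $A$ is the same as a map $\fm\to\Omega^nA=k$. An $n$-endomorphism of the unit of $\Lag_n$ is a Lagrangian structure on some $\g^\tp$, that is, a $(-1)$-shifted symplectic form $\omega$ on $B\g$.

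The $I$-algebra $K^\tp=\Phi(G^\tp)$ has value $K_0$ on the largest cell and $k$ elsewhere. The next lemma is the precise sense in which $\Q(\g^\tp)$ is given by a mixed complex.

\begin{lemma}\label{lem:top}
The action of $K$ on $\Q(\g^\tp)$ is restricted from an action of $K^\tp$. The resulting $K_0$-module on the largest cell is the value of the functor $\Q$ for $n=0$ on $(\g,\omega)$.
\end{lemma}

\begin{proof}
The diagram $\h(\g^\tp)$ is the pullback of $\h(\g)^\tp\to\fa^\tp$ along $\fa\to\fa^\tp$. As $\fa$ has no cochains supported in weight $2$, the map to $A$ comes from $\h(\g)^\tp$. Hence the action of $G$ on $(V\to\h_0)^\tp$ is restricted from $G^\tp$, which gives the first claim.

In general, $T(\fb\to\fm)$ is the fibre over $\fb$ of the map $\fb\times\fm\to\fb\times A$ given by the difference of the two maps to $A$. Apply this to $(V\to\h_0)^\tp$ and evaluate $N$ on the largest cell. We get the fibre of the corresponding map $V\times\h_0\to V\times k$, with its actions of $G$ and $\Omega k$. This is $T(V\to\h_0)$ for $n=0$.
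\end{proof}

\subsection{The BV Complex}\label{sec:bv}

Now let $n=0$, so that $\omega\colon\h\to k$ is a character, and assume it is symplectic. The complex $W=C_*(V;k_\omega)$ is the linear BV quantization of the tangent complex. It has one-dimensional cohomology \cite[\S4.2]{GH}.

\begin{lemma}\label{lem:divide}
There is an equivalence of mixed complexes
\[ \Q(\g,\omega)\simeq W^{-1}\otimes C_*(\h_0;k_\omega). \]
\end{lemma}

\begin{proof}
Let $(V\to\fm)\in\cD$, and write $\omega$ also for the character of $\fm$. The Lie algebra $V\times_k\fm$ is the fibre of the difference character on $V\times\fm$. So, as an ordinary $V$-module, the chains of its kernel at $c=1$ are $k_{-\omega}\otimes C_*(\fm;k_\omega)$, with $V$ acting only on the first factor. The comparison map from $\Gamma(V;-)$ to $C^*(V;-)$ therefore gives a natural map
\[ \theta\colon\Psi(V\to\fm)\to C^*\bigl(V;k_{-\omega}\otimes C_*(\fm;k_\omega)\bigr)=\Hom\bigl(W,C_*(\fm;k_\omega)\bigr). \]
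It is compatible with \eqref{eq:linear}, and in particular with actions of $G$.

The element $1$ comes from the graph of $V\to\fm$, and $\theta$ takes it to the induced map $W\to C_*(\fm;k_\omega)$. For $\fm=V$ this is the identity of $W$. By Lemma~\ref{lem:key} the source of $\theta$ is then spanned by $1$, and the target is one-dimensional, so $\theta$ is an equivalence. By \eqref{eq:linear}, $\theta$ is an equivalence on every term of the \v Cech nerve \eqref{eq:cech}. Its source and target both take this nerve to a colimit diagram, so $\theta$ is an equivalence for $\fm=\h_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
By Lemma~\ref{lem:top} we may assume $n=0$. The coinvariants of $K_0=U(\fa)$ on $C_*(\h_0;k_\omega)$ are $C_*(\h;k_\omega)$. So Lemma~\ref{lem:divide} and \eqref{eq:weil} give
\[ \Q(X)^\vee[[t]]\simeq W\otimes\Bigl(\prod\nolimits_p\Omega^p(X)[[t]],\ L_Q+t\,d+\omega\wedge\Bigr). \]
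We replace $\g$ by a minimal $L_\infty$-model. By the formal Poincar\'e and Darboux lemmas we may assume $\omega=\sum_{i=1}^m dx^i\,d\xi_i$, with $x^i$ even and $\xi_i$ odd, and $Q=\{S,-\}$ with $S$ at least cubic.

The rest is the computation of \cite{S}. The operator $\omega\wedge$ is a Koszul differential in the odd variables $dx^i$ and the even variables $d\xi_i$. Let $\Lambda=\sum_i\partial_{dx^i}\partial_{d\xi_i}$. On a monomial with $a$ factors $dx$ and $b$ factors $d\xi$, the commutator $[\omega\wedge,\Lambda]$ is $m-a+b$. Dividing $\Lambda$ by this number, where it is nonzero, gives a contraction $h$ onto
\[ \cO(X)[[t]]\cdot\mathrm{vol},\qquad \mathrm{vol}=dx^1\cdots dx^m . \]
Write $\pi$ for the projection. The line spanned by $\mathrm{vol}$ is $W^{-1}$, so it cancels the factor $W$.

Filter by the polynomial degree in $x,\xi$ plus twice the power of $t$. This filtration is complete and is preserved by $h$. The perturbation $L_Q+t\,d$ raises it, because the model is minimal. Hence the perturbation lemma applies.

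A term of the transferred differential has $j$ factors $h$ and $j+1$ factors $L_Q$ or $t\,d$, and it must preserve form degree. Since $h$ lowers form degree by two, exactly $2j$ of the factors are $t\,d$. Therefore $j\leq1$, and the transferred differential is
\[ \pi L_Q-t^2\,\pi\,d\,h\,d . \]
On $f\,\mathrm{vol}$, the first $d$ differentiates in $\xi_i$, then $h$ removes $dx^i\,d\xi_i$, and $\pi d$ differentiates in $x^i$. So the second term is $\pm t^2\Delta$, where $\Delta=\sum_i\partial_{x^i}\partial_{\xi_i}$. The first term is the Lie derivative of half-densities along $Q$. It equals $\{S,-\}+\Delta S$, the last summand coming from the action on $\mathrm{vol}$.
\end{proof}

\begin{ex}
If $S=0$, we get the completion of the linear BV complex of \cite{GH}. If $X$ is the derived critical locus of a formal power series $f$ of order at least three, then $S=f$ and $\Delta S=0$, and we get the twisted de Rham complex with differential $\hbar\,d+df\wedge$. For an isolated singularity its cohomology is free over $k[[t]]$, of rank the Milnor number. So $\Q$ detects the interaction even after inverting $t$.
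\end{ex}

\subsection{Quantized AKSZ Theories}

\begin{proof}[Proof of Corollary~\ref{cor:aksz}]
Let $\mathcal F$ be the $\infty$-category of finite spaces $M$ equipped with a $0$-cycle $\mu$ in $C_*(M;k)$, symmetric monoidal under disjoint union. Calaque, Haugseng and Scheimbauer \cite{CHS} construct a symmetric monoidal functor from $\mathrm{Bord}_n^{\mathrm{or}}$ to iterated cospans in $\mathcal F$. It takes a bordism to its homotopy type with its relative fundamental class.

For a finite space $M$, let $\g^M$ be the cotensor in $\Lie$, so that $B\g^M$ is the formal moduli problem $\Map(M,X)$. Each point of $M$ gives an evaluation map $\g^M\to\g$, along which we pull back $\omega$. Extending linearly gives a map $\mu\mapsto\int_\mu\omega$ from $C_*(M;k)$ to the complex of closed $2$-forms on $B\g^M$, natural in $M$. Thus
\[ (M,\mu)\mapsto\Bigl(\g^M,\int_\mu\omega\Bigr) \]
is a symmetric monoidal functor $\mathcal F^{\mathrm{op}}\to\cP$ that takes pushouts to pullbacks. It carries iterated cospans to iterated isotropic correspondences.

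On a cell given by an $i$-dimensional bordism $M$, the pairing \eqref{eq:pairing} is the pairing of $C^*(M;V)$ with $C^*(M,\partial M;V)[i-n]$ given by $\omega$ and integration. It is perfect by Poincar\'e--Lefschetz duality. The functor therefore lands in $\Lag_n$, and the values of its composite with $\Q$ are given by Theorem~\ref{thm:main}.
\end{proof}

\subsection{Quantization in Families}

\begin{propn}
The functor $\Q$ is defined over every commutative dg $k$-algebra $R$, for Lie algebras that are perfect over $R$. It satisfies Theorem~\ref{thm:classical} and is natural in $R$.
\end{propn}

\begin{proof}
Up to and including Theorem~\ref{thm:classical}, the arguments apply over $R$ without change, provided we choose cofibrant models in Lemma~\ref{lem:key}. Every step of the construction except $\Gamma$ commutes with base change. Since $\Gamma$ is right adjoint to a functor that is natural in $R$, it is lax natural in $R$, and hence so is $\Q$. By Theorem~\ref{thm:classical} it suffices to check that the comparison maps are equivalences on $U$ and on $\Psi(V\to V)$. For $U$ the base is $0$, so $\Gamma$ is the identity. For $\Psi(V\to V)$ this follows from Lemma~\ref{lem:key}.
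\end{proof}

Taking limits over affine schemes, we obtain a quantization functor for families of pointed formal Lagrangian correspondences over any derived stack.

\appendix

\section{Algebras in Spans}

Here we prove the coherence statement used in Proposition~\ref{prop:Phi}. It is an instance of the relation between $2$-Segal objects and algebras in spans \cite{St}. When all kernels vanish, it corresponds to the comparison of cospans with Morita categories in \cite{HMS}.

\begin{propn}\label{prop:spans}
There is a symmetric monoidal functor $\Span_I(\cE)^{\mathrm v}\to\Alg_I(\cV)$, natural in $I$, that takes $Y$ to an $I$-algebra with values $NY(b)$ and multiplications
\[ \prod\nolimits_{b\in c(o)}NY(b)\leftarrow NY(o)\to NY(|o|). \]
\end{propn}

\begin{proof}
Let $\cE_\times\to\mathrm{Fin}_*^{\mathrm{op}}$ be the Cartesian fibration classifying the commutative monoid $(\cE,\times)$. An object is a finite family $(e_s)_{s\in S}$. A morphism $(e'_{s'})_{s'\in S'}\to(e_s)_{s\in S}$ consists of a pointed map $f\colon S_+\to S'_+$ and maps $e'_{s'}\to\prod_{f(s)=s'}e_s$. Call it \emph{backward} if all these maps are Cartesian, and \emph{forward} if $f$ is a bijection and they are all vertical.

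We use two facts from \cite[\S\S2--3]{HHLN}. First, $\cV^\otimes$ is the $\infty$-category of spans in $\cE_\times$ with these backward and forward legs. Second, a functor into an $\infty$-category of spans is the same as a functor $F$ on the twisted arrow category with the following properties: for composable arrows $\phi$ and $\psi$, the map $F(\psi\phi)\to F(\phi)$ is backward, the map $F(\psi\phi)\to F(\psi)$ is forward, and the squares formed by such maps are pullbacks.

Let $\phi\colon o\to o'$ be a morphism of grids and let $b\in c(o')$. Factor $o\to o'\to b$ as an inert map $o\to o_b$ followed by an active one. This factorization is functorial, so we may define
\[ F(\phi)=\bigl(NY(o_b)\bigr)_{b\in c(o')}. \]
Let $\psi\colon o'\to o''$ and $e\in c(o'')$. The $e$-component of $F(\psi\phi)\to F(\phi)$ is
\[ NY(o_e)\to\prod\nolimits_{\psi(b)=e}NY(o_b). \]
The cells of $o_e$ are partitioned by the $o_b$. By Lemma~\ref{lem:N}(i) this map is an equivalence on kernels, hence Cartesian. The $e$-component of $F(\psi\phi)\to F(\psi)$ is induced by the active map $o_e\to o'_e$, hence vertical. A commutative square with two opposite Cartesian sides and two opposite vertical sides is a pullback. So $F$ defines a functor $\Grid_I\to\cV^\otimes$ over $\mathrm{Fin}_*$. If $\phi$ is inert then $o_b=b$, so this functor preserves inert morphisms and is an $I$-algebra. The formula is natural in $I$.

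This gives a map on spaces of objects. It used only that $\cE\to\Lie$ is a Cartesian fibration over a base with finite limits, whose fibres are pointed with finite limits and whose pullback functors preserve them. The map is natural in such fibrations and compatible with their products. Apply it to the fibrations with fibres $\mathrm{Fun}([m],\cE_\fb)$, whose $\infty$-categories of spans map naturally to $\mathrm{Fun}([m],\cV)$. Letting $[m]$ vary, we obtain a map of complete Segal spaces, that is, a functor $\Span_I(\cE)^{\mathrm v}\to\Alg_I(\cV)$. Finally, the Cartesian product makes $\cE\to\Lie$ a commutative monoid among such fibrations, so this functor is symmetric monoidal.
\end{proof}

\end{document}
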